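\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\F}{\mathcal{F}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title{Invariant measures of K\"ahler laminations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By Ahlfors' lemma, a compact Riemann surface lamination with a leaf covered
by $\CC$ has an invariant transverse measure. We determine whether this
extends to compact laminations by K\"ahler manifolds of dimension $n\geq 2$.
If almost every leaf, with respect to a harmonic measure, is covered by
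$\CC^n$, or merely has no nonconstant bounded plurisubharmonic function, then
the measure is completely invariant. However, one dense leaf biholomorphic to
$\CC^n$ does not suffice. The reason is that $\CC^n$ carries a complete
K\"ahler metric of bounded geometry with a linear isoperimetric inequality.
\end{abstract}

\maketitle

\section{Introduction}

Let $\F$ be a lamination of a compact metrizable space $M$ by complex
manifolds of dimension $n$. It is a K\"ahler lamination if the leaves carry
K\"ahler forms $\omega$ that vary continuously from leaf to leaf, as happens
whenever $M$ is holomorphically embedded in a K\"ahler manifold. An invariant
transverse measure is a nonzero, locally finite measure on the transversals
that is preserved by holonomy. Such measures correspond to closed positive
currents of integration along the leaves (\cite{Su}). They exist as soon as
one leaf contains compact domains whose boundary area is arbitrarily small
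compared with their volume (\cite{Pl}, \cite{GP}). For $n=1$, the
length--area lemma of Ahlfors provides such domains in every leaf covered by
$\CC$. Hence the complex structure of a single leaf can force the existence
of an invariant transverse measure (see \cite{Ca1}).

Every compact lamination with a leafwise metric has a harmonic measure $m$
(\cite{Ga}). The logarithmic derivative of the leafwise density of $m$ is a
closed one-form $\kappa$ along the leaves, called the modular form. It
vanishes exactly when $m$ is completely invariant, that is, locally the
product of the leafwise volume and an invariant transverse measure.

Our subject is the case $n\geq 2$, where the length--area method no longer
applies. Following \cite{LZ}, we call a connected complex manifold
\emph{ultra-Liouville} if its bounded plurisubharmonic functions are
constant; we do not require these functions to be continuous. Every manifold
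covered by $\CC^n$ is ultra-Liouville. There are two ways in which the
one-dimensional theorem could extend to compact K\"ahler laminations:

\begin{enumerate}
\item If all the leaves are covered by $\CC^n$, or more generally are
ultra-Liouville, is there an invariant transverse measure? For Hermitian
laminations the answer is no (Example \ref{BorelExample}).

\item Is one leaf biholomorphic to $\CC^n$ enough? This would follow if no
complete K\"ahler metric of bounded geometry on $\CC^n$ could satisfy a
linear isoperimetric inequality.
\end{enumerate}

We show that the answer to (1) is yes and that the answer to (2) is no, for
every $n\geq 2$.

In Section \ref{modularSection}, we recall the facts about harmonic measures
that we need and prove an estimate for the modular form. In Section
\ref{pshSection}, we study negative $\omega$-plurisubharmonic functions on a
leaf. On an ultra-Liouville leaf they satisfy a Harnack inequality whose
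multiplicative constant is arbitrarily close to $1$ (Proposition
\ref{fineHarnack}). On the other hand, the K\"ahler condition provides such a
function that equals $-\lambda$ on a unit ball and vanishes outside a set of
volume $O(\lambda^n)$ (Proposition \ref{volumeProp}).

In Section \ref{mainSection}, we compare these two facts along Brownian
paths. Theorem \ref{mainTheorem} states that if $m$-almost every leaf is
ultra-Liouville, then $\kappa=0$ and the entropy of $m$ vanishes. This
answers (1) with no hypothesis on growth, curvature or transverse regularity
(Corollary \ref{existenceCor}).

In Section \ref{metricSection}, we consider a Fatou--Bieberbach domain
$\Omega\cong\CC^2$, the basin of attraction of a H\'enon map. If
$z_0,z_1,\dots$ are the successive coordinates of an orbit, we prove that
\begin{equation*}
\omega=\sum_{j\geq 0}\frac{i\,dz_j\wedge d\bar z_j}{(1+|z_j|^2)^2}
\end{equation*}
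is a complete K\"ahler metric of bounded geometry on $\Omega$, and that
$\omega^2$ has a bounded primitive. Consequently $\CC^n$ has, for $n\geq2$, a
complete K\"ahler metric of bounded geometry with positive Cheeger constant
and positive bottom of the spectrum (Theorem \ref{metricTheorem}). In Section
\ref{singleLeafSection}, we realize this manifold as a dense leaf of a
compact K\"ahler lamination with no invariant transverse measure (Theorem
\ref{counterexampleTheorem}), which answers (2). Section
\ref{examplesSection} contains examples that test the hypotheses of Theorem
\ref{mainTheorem}.

Earlier work on Ahlfors' construction in higher dimension concerns
nondegenerate holomorphic maps from $\CC^n$, or from other open manifolds, to
a compact manifold. Carlson and Griffiths \cite{CG}, de Th\'elin \cite{dT},
and Burns and Sibony \cite{BS} obtain equidistribution or closed currents
under hypotheses that compare the growth of the degrees of the map. As noted
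in \cite{dT}, the inclusion of a Fatou--Bieberbach domain shows that some
hypothesis is needed. That observation does not decide (2), because the
metric induced by the inclusion is incomplete, while a leaf is complete and
has bounded geometry. For laminations with $n\geq2$, Forn\ae ss, Sibony and
Wold \cite{FSW} showed that even directed positive $dd^c$-closed currents may
fail to exist, and Dinh and Sibony include the ergodic theory of such
laminations among their open problems \cite[Section 10]{DS}. The entropy
theory of harmonic measures is due to Kaimanovich \cite{Ka}. We know of no
earlier answer to (1) or (2).

\section{Properties of the modular form for compact laminations}
\label{modularSection}

Let $(M,\F,\omega)$ be a compact K\"ahler lamination of dimension $n$. Thus
$M$ is covered by finitely many flow boxes $D\times T$, with $D$ a polydisc
in $\CC^n$. The changes of coordinates have locally the form
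$(z,t)\mapsto(g(z,t),\tau(t))$, with $g$ holomorphic in $z$. The form
$\omega$ is K\"ahler on each leaf, and its coefficients and all their
leafwise derivatives are continuous.

We write $L_x$ for the leaf through $x$, and $d$, $B(x,r)$, $dV$ for the
leafwise distance, open balls and volume. By compactness, the leaves are
complete and have uniformly bounded geometry. After multiplying $\omega$ by a
constant, we may assume that each ball $B(x,3)$ lies in a plaque, at a
definite coordinate distance from its boundary. Until the end of Section
\ref{mainSection}, the letter $C$ denotes positive constants that depend only
on $(M,\F,\omega)$.

Let $\Delta=\operatorname{div}\operatorname{grad}$ be the leafwise Laplacian,
and let $p_t(x,y)$ be its heat kernel. The following are standard
consequences of bounded geometry.

\begin{proposition}\label{heatProp}
(See \cite{LY}) On every leaf, and on the universal cover of every leaf:
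\begin{enumerate}
\item $\vol B(x,1)\geq 1/C$, and $p_1(x,y)\geq 1/C$ if $d(x,y)\leq 3$.
\item $\int p_t(x,y)\,dV(y)=1$, and $\int p_1(x,y)\,d(x,y)\,dV(y)\leq C$.
\item $p_t(x,y)\leq C\,p_{t+1}(x,y')$ if $t\geq 1$ and $d(y,y')\leq 1$.
\item Every positive harmonic function $h$ satisfies $|d\log h|\leq C$.
\end{enumerate}
\end{proposition}

A probability measure $m$ on $M$ is \emph{harmonic} if $\int\Delta f\,dm=0$
for every function $f$ that is continuous together with its leafwise
derivatives of order at most two. Let $(\xi_t)$ be the leafwise Brownian
motion generated by $\Delta$. Let $\E_x$ denote expectation over the paths
with $\xi_0=x$, and put $\E=\int\E_x\,dm(x)$.

\begin{proposition}\label{GarnettProp}
(Proved in \cite{Ga}; see \cite{Ca2} for laminations) Harmonic measures
exist. If $m$ is harmonic, then $(\xi_t)$ is stationary under $\E$. A
probability measure is harmonic if and only if in each flow box it has the
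form $h(z,t)\,dV(z)\,d\nu(t)$, where $h(\cdot,t)$ is positive and harmonic
for $\nu$-almost every $t$.
\end{proposition}

On overlapping plaques the densities $h$ differ by locally constant factors.
So the forms $d\log h$ define a closed one-form $\kappa$ on $m$-almost every
leaf, the \emph{modular form} (see \cite{Ca2}, \cite{Ma}). On the universal
cover of such a leaf we have $\kappa=d\log h$ for a global positive harmonic
function $h$, which deck transformations multiply by constants. In particular
$|\kappa|\leq C$. If $\kappa=0$ almost everywhere, the densities can be
absorbed into the measures $\nu$, which then form an invariant transverse
measure. In this case $m$ is \emph{completely invariant}.

The \emph{entropy} of $m$ is (\cite{Ka})
\begin{equation*}
\lim_{N\to\infty}\frac1N\,\E\left[-\log p_N(\xi_0,\xi_N)\right]\geq 0.
\end{equation*}
The next lemma is a form of Kaimanovich's comparison between the modular form
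and the entropy.

\begin{lemma}\label{modularLemma}
Let $m$ be a harmonic measure, let $N\geq1$, and let $K_N$ be the integral of
$-\kappa$ along the path $\xi|_{[0,N]}$. Then
\begin{equation*}
\E[K_N]=N\int_M|\kappa|^2\,dm.
\end{equation*}
Moreover, for $m$-almost every $x$ and every Borel set $S\subset L_x$,
\begin{equation}\label{weightBound}
\E_x\left[e^{K_N}\,\mathbf 1_S(\xi_N)\right]\leq C\vol(S).
\end{equation}
\end{lemma}

\begin{proof}
Lift the path to the universal cover of $L_x$, starting at a lift $\tilde x$
of $x$. Then $K_N=\log h(\tilde x)-\log h(\tilde\xi_N)$. The function
$\log h$ has bounded gradient, and $\Delta\log h=-|\kappa|^2$. By Dynkin's
formula,
\begin{equation*}
\E_x[K_N]=\int_0^N\E_x\left[|\kappa|^2(\xi_t)\right]dt,
\end{equation*}
and stationarity gives the first assertion.

Let $\tilde p$ be the heat kernel of the cover, and let $\tilde S$ be a Borel
set in the cover that projects bijectively onto $S$. For a deck
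transformation $\gamma$ we have
$h(\tilde x)/h(\gamma^{-1}y)=h(\gamma\tilde x)/h(y)$. So the left side of
\eqref{weightBound} equals
\begin{equation*}
\int_{\tilde S}\frac{1}{h(y)}\sum_\gamma
\tilde p_N(y,\gamma\tilde x)\,h(\gamma\tilde x)\,dV(y).
\end{equation*}
The balls $B(\gamma\tilde x,1)$ are disjoint, because $B(x,1)$ lies in a
plaque. By Proposition \ref{heatProp}, the sum is therefore at most
\begin{equation*}
C\int\tilde p_{N+1}(y,z)\,h(z)\,dV(z)\leq C\,h(y).\qedhere
\end{equation*}
\end{proof}

\section{Properties of $\omega$-plurisubharmonic functions on the leaves}
\label{pshSection}

We write $dd^c=i\partial\bar\partial$. For a leaf $L$, let $\mathcal P(L)$ be
the set of $\omega$-plurisubharmonic functions $u\leq0$ on $L$. These are
the nonpositive functions $u\not\equiv-\infty$ such that $u+\psi$ is
plurisubharmonic whenever $\omega=dd^c\psi$ locally. For $u\in\mathcal P(L)$
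and $x\in L$, put
\begin{equation*}
s_u(x)=-\sup_{B(x,1)}u\in[0,\infty).
\end{equation*}
By the sub-mean value property, this supremum is also an essential supremum.

\begin{lemma}\label{crudeHarnack}
There is a constant $C_1$ such that for every leaf $L$, all
$u\in\mathcal P(L)$, all $x,y\in L$ and all $A\geq1$,
\begin{equation*}
A+s_u(x)\leq e^{C_1(1+d(x,y))}\left(A+s_u(y)\right).
\end{equation*}
\end{lemma}

\begin{proof}
We have $\Delta u\geq-2n$, so $-u+2nt$ is a nonnegative supersolution of the
heat equation. If $d(x,y)\leq1$ and $y'\in B(y,1)$, Proposition
\ref{heatProp}(1) gives
\begin{equation*}
-u(y')+2n\geq\int_{B(x,1)}p_1(y',z)\,(-u(z))\,dV(z)\geq\frac{s_u(x)}{C}.
\end{equation*}
Hence $s_u(x)\leq C(1+s_u(y))$, and so $A+s_u(x)\leq(C+1)(A+s_u(y))$. The
general case follows by subdividing a geodesic from $x$ to $y$.
\end{proof}

On an ultra-Liouville leaf the multiplicative constant can be brought close
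to $1$, provided that $A$ is large.

\begin{proposition}\label{fineHarnack}
Let $(M,\F,\omega)$ be a compact K\"ahler lamination, and fix $\delta,R>0$.
For $A\geq1$, let $G_A$ be the set of points $x\in M$ such that
\begin{equation}\label{fineIneq}
A+s_u(x)\leq e^{\delta}\left(A+s_u(y)\right)
\end{equation}
for all $u\in\mathcal P(L_x)$ and all $y\in L_x$ with $d(x,y)\leq R$. Then
the sets $G_A$ are universally measurable and increase with $A$, and their
union contains every ultra-Liouville leaf.
\end{proposition}

\begin{proof}
Inequality \eqref{fineIneq} says that
$s_u(x)\leq e^\delta s_u(y)+(e^\delta-1)A$, so the sets increase.

Suppose that $L=L_x$ is ultra-Liouville and that $x$ lies in none of them.
Then there are $u_j\in\mathcal P(L)$ and points $y_j$ with $d(x,y_j)\leq R$
such that
\begin{equation*}
s_{u_j}(x)>e^\delta s_{u_j}(y_j)+(e^\delta-1)j.
\end{equation*}
In particular $s_{u_j}(x)\to\infty$. The functions $v_j=u_j/s_{u_j}(x)\leq0$
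satisfy
\begin{equation}\label{rescaled}
dd^cv_j\geq-\frac{\omega}{s_{u_j}(x)},\qquad
\sup_{B(x,1)}v_j=-1,\qquad \sup_{B(y_j,1)}v_j>-e^{-\delta}.
\end{equation}
We apply the compactness theorem for subharmonic functions and Hartogs' lemma
(\cite[Section 3.2]{Ho}), after adding local potentials. Since $L$ is
connected, a subsequence of $(v_j)$ converges in $L^1_{\mathrm{loc}}(L)$ to a
plurisubharmonic function $v\leq0$. The function $e^v$ is bounded and
plurisubharmonic, so $v$ is constant. This constant is at most $-1$, because
$v_j\leq-1$ on $B(x,1)$. Hartogs' lemma now gives
\begin{equation*}
\limsup_{j\to\infty}\ \sup_{B(x,R+1)}v_j\leq-1,
\end{equation*}
which contradicts \eqref{rescaled}.

For measurability, enumerate the plaques of $L_x$ by the finite chains of
plaques that start at $x$. This can be done in a way that is Borel in $x$. A
locally integrable function on $L_x$ is then encoded by its restrictions to
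these plaques, that is, by a point of the Polish space
$L^1_{\mathrm{loc}}(D)^{\mathbb N}$. Agreement on overlaps, nonpositivity,
and the inequality $\omega+dd^cu\geq0$ of currents are Borel conditions.
Essential suprema over leafwise balls are Borel functions. Hence the triples
$(x,y,u)$ with $d(x,y)\leq R$ that violate \eqref{fineIneq} form a Borel set.
Its projection $M\setminus G_A$ is analytic, and so it is universally
measurable (\cite[Theorem 21.10]{Ke}).
\end{proof}

The next proposition is where the condition $d\omega=0$ is essential. The
function in it is a relative extremal function in the sense of Bedford and
Taylor \cite{BT1} and Guedj and Zeriahi \cite{GZ}, and the argument is the
usual computation of the Monge--Amp\`ere mass of an envelope.

\begin{proposition}\label{volumeProp}
Let $(M,\F,\omega)$ be a compact K\"ahler lamination of dimension $n$. For
every $x\in M$ and every $\lambda\geq1$, there is a function
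$u=u_{x,\lambda}\in\mathcal P(L_x)$ such that
\begin{equation*}
s_u(x)=\lambda,\qquad \vol\{u<0\}\leq C\lambda^n.
\end{equation*}
\end{proposition}

\begin{proof}
Put $L=L_x$. There is a smooth function $\rho$ on $L$ with bounded first and
second derivatives such that $\rho-d(x,\cdot)$ is bounded. For instance, take
$\rho=\sum_P d(x,P)\chi_P$, where $P$ runs over the plaques of $L$, and the
$\chi_P$ are the restrictions of a partition of unity subordinate to the flow
boxes. Let $\theta:\mathbb R\to[0,1]$ be smooth, equal to $1$ on
$(-\infty,1]$ and to $0$ on $[2,\infty)$. For large $r$, the function
$v=-\lambda\,\theta(\rho/r)$ belongs to $\mathcal P(L)$, has compact support,
and equals $-\lambda$ on $B(x,1)$.

Let $u$ be the upper semicontinuous regularization of
\begin{equation*}
\sup\left\{w\in\mathcal P(L):\ w\leq-\lambda\text{ on }B(x,1)\right\}.
\end{equation*}
Then $u\in\mathcal P(L)$ and $v\leq u\leq0$. So $u$ has compact support,
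$-\lambda\leq u\leq0$, and $u=-\lambda$ on $B(x,1)$. Let
$\mu=(\omega+dd^cu)^n$ be its Monge--Amp\`ere measure.

First, $\mu=0$ on the open set $\{u<0\}\setminus\overline{B(x,1)}$. Indeed,
each point of this set lies in a coordinate ball, contained in the set, on
which $u\leq-2\varepsilon$ and $\omega=dd^c\psi$ with
$|\psi|\leq\varepsilon$, for some $\varepsilon>0$. By
\cite[Proposition 9.1]{BT1}, there is a plurisubharmonic function
$w\geq u+\psi$ that equals $u+\psi$ outside a smaller ball and satisfies
$(dd^cw)^n=0$ inside it. The maximum principle gives $w\leq-\varepsilon$. So
$w-\psi$, extended by $u$, is one of the functions in the supremum, and
therefore $w-\psi=u$.

Second, $\mu\leq\omega^n$ on $\{u=0\}$. Indeed, the Monge--Amp\`ere operator
is local in the plurifine topology (\cite{BT2}), so
\begin{equation*}
\left(\omega+dd^c\max(u,-\varepsilon)\right)^n
\geq\mathbf 1_{\{u>-\varepsilon\}}\,\mu\geq\mathbf 1_{\{u=0\}}\,\mu .
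\end{equation*}
As $\varepsilon\to0$, the function $\max(u,-\varepsilon)$ tends uniformly to
$0$, and the left side tends weakly to $\omega^n$.

Finally, since $d\omega=0$ and $u$ has compact support, Stokes' theorem shows
that $\mu$ and $\omega^n$ have the same mass on a relatively compact
neighborhood of the support of $u$. The three facts together give
\begin{equation*}
\int_{\{u<0\}}\omega^n\leq\mu\left(\{u<0\}\right)
\leq\mu\left(\overline{B(x,1)}\right)\leq C\lambda^n .
\end{equation*}
The last step is the Chern--Levine--Nirenberg inequality in a plaque that
contains $B(x,3)$.
\end{proof}

\section{Case of ultra-Liouville leaves}\label{mainSection}

\begin{theorem}\label{mainTheorem}
Let $(M,\F,\omega)$ be a compact K\"ahler lamination, and let $m$ be a
harmonic measure. Suppose that $L_x$ is ultra-Liouville for $m$-almost every
$x$. Then $m$ is completely invariant, and its entropy is zero.
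\end{theorem}

\begin{proof}
Fix $\delta>0$. Given $R>0$ and $A\geq 1$, define, for $x$ and $y$ on the
same leaf,
\begin{equation*}
\ell(x,y)=
\begin{cases}
\delta & \text{if } x\in G_A \text{ and } d(x,y)\leq R,\\
C_1(1+d(x,y)) & \text{otherwise.}
\end{cases}
\end{equation*}
The variable $d(\xi_0,\xi_1)$ is integrable by Proposition \ref{heatProp}(2).
For each $R$ we have $m(G_A)\to1$ as $A\to\infty$, by Proposition
\ref{fineHarnack}. We may therefore choose first $R$ and then $A$ so that
$\E[\ell(\xi_0,\xi_1)]\leq2\delta$. For an integer $N\geq1$, put
\begin{equation*}
H_N=A\exp\sum_{j=0}^{N-1}\ell(\xi_j,\xi_{j+1})\geq1 .
\end{equation*}
By stationarity,
\begin{equation}\label{logH}
\E[\log H_N]\leq\log A+2\delta N .
\end{equation}

Consider a path with $\xi_0=x$ and $H_N\leq\lambda$, and let
$u=u_{x,\lambda}$ be given by Proposition \ref{volumeProp}. Applying
\eqref{fineIneq} or Lemma \ref{crudeHarnack} to each of the $N$ steps, we
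obtain
\begin{equation*}
A+\lambda=A+s_u(\xi_0)\leq\frac{H_N}{A}\left(A+s_u(\xi_N)\right)
\leq\lambda+\frac{\lambda}{A}\,s_u(\xi_N).
\end{equation*}
Thus $s_u(\xi_N)>0$, and in particular $u(\xi_N)<0$. So all the paths from
$x$ with $H_N\leq\lambda$ end in one open set of volume at most
$C\lambda^n$.

We use this with $\lambda=2^{k+1}$ on the event $2^k\leq H_N<2^{k+1}$. By
\eqref{weightBound}, for $m$-almost every $x$,
\begin{equation*}
\E_x\left[e^{K_N}H_N^{-n-1}\right]
\leq C\sum_{k\geq0}2^{-k(n+1)}\,2^{(k+1)n}\leq C .
\end{equation*}
Integrate with respect to $m$, and apply Jensen's inequality and
\eqref{logH}. This gives
\begin{equation}\label{finalIneq}
\E[K_N]\leq(n+1)\left(\log A+2\delta N\right)+C .
\end{equation}
Divide by $N$ and let $N\to\infty$. By Lemma \ref{modularLemma},
$\int|\kappa|^2\,dm\leq2(n+1)\delta$. Since $\delta$ is arbitrary, $\kappa=0$
almost everywhere.

The variable $-\log p_N(\xi_0,\xi_N)$ also satisfies \eqref{weightBound} in
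place of $K_N$, with equality and $C=1$. So it satisfies \eqref{finalIneq},
and the entropy is zero.
\end{proof}

\begin{corollary}\label{existenceCor}
Let $(M,\F,\omega)$ be a compact K\"ahler lamination all of whose leaves are
ultra-Liouville. Then every nonempty closed saturated subset of $M$ supports
an invariant transverse measure. This applies in particular if each leaf is
the image of a holomorphic map defined on some $\CC^k$, or is a Zariski open
subset of a compact complex manifold.
\end{corollary}

\begin{proof}
A closed saturated subset is itself a compact K\"ahler lamination, so it has
a harmonic measure, to which Theorem \ref{mainTheorem} applies. For the last
statement, bounded plurisubharmonic functions are constant on $\CC^k$ and on
compact connected manifolds, and they extend across proper analytic subsets.
\end{proof}

\begin{corollary}\label{pshCor}
Let $(M,\F,\omega)$ be a compact K\"ahler lamination with no invariant
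transverse measure. Then, for every harmonic measure $m$, almost every leaf
carries a nonconstant bounded plurisubharmonic function.
\end{corollary}

\begin{proof}
The union $Y$ of the ultra-Liouville leaves is universally measurable, by the
encoding in the proof of Proposition \ref{fineHarnack}. If $m(Y)>0$, the
normalized restriction of $m$ to $Y$ is harmonic by Proposition
\ref{GarnettProp}. Theorem \ref{mainTheorem} then yields an invariant
transverse measure.
\end{proof}

\begin{remark}
If $M$ is holomorphically embedded in a K\"ahler manifold, the measure in
Corollary \ref{existenceCor} defines a nonzero closed positive current of
bidimension $(n,n)$ directed by $\F$.
\end{remark}

\section{A nonamenable K\"ahler metric on $\CC^n$}\label{metricSection}

Consider the H\'enon automorphism $f(z,w)=(w,\,w^2+z/100)$ of $\CC^2$. For
$x=(z_0,z_1)$ we have $f^j(x)=(z_j,z_{j+1})$, where
\begin{equation}\label{recurrence}
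z_{j+1}=z_j^2+\frac{z_{j-1}}{100},\qquad j\geq1 .
\end{equation}
We regard each $z_j$ as a polynomial function of $x$. Any two consecutive
terms determine the whole sequence. The eigenvalues of $df$ at the origin are
$\pm1/10$. The basin of an attracting fixed point of an automorphism of
$\CC^2$ is biholomorphic to $\CC^2$ (\cite[Appendix]{RR}), so
\begin{equation*}
\Omega=\{x\in\CC^2:\ z_j(x)\to0\}\cong\CC^2 .
\end{equation*}
The next two statements are explicit forms of the hyperbolicity of small
perturbations of $w\mapsto w^2$; compare \cite{FS}, \cite{HO}.

\begin{lemma}\label{orbitLemma}
Let $(z_j)_{j\geq0}$ satisfy \eqref{recurrence}.
\begin{enumerate}
\item If $|z_{k-1}|\leq3$ and $|z_k|\leq0.8$, then
$|z_j|\leq0.8\,(0.9)^{j-k}$ for all $j\geq k$.
\item If $|z_k|\geq1.9$ and $|z_{k+1}|\leq1.2\,|z_k|$, then
$|z_j|\geq70^{k-j}|z_k|$ for $0\leq j\leq k$.
\item If $z_j\to0$, there is at most one index $j$ with $2\leq|z_j|\leq100$.
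\end{enumerate}
\end{lemma}

\begin{proof}
For (1), put $b_j=0.8\,(0.9)^{j-k}$. We have $|z_{k+1}|\leq0.67\leq b_{k+1}$.
If the bound holds at $j-1$ and $j$, then
$|z_{j+1}|\leq0.8\,b_j+b_{j-1}/100\leq b_{j+1}$.

For (2), if $k\geq1$, then
\begin{equation*}
|z_{k-1}|=100\,|z_{k+1}-z_k^2|\geq100\,|z_k|\left(|z_k|-1.2\right)
\geq70\,|z_k| .
\end{equation*}
So the hypothesis holds again at $k-1$, and we continue by induction.

For (3), we may assume that some term has modulus at least $2$. Apply (2) to
the last such term. All earlier terms then have modulus at least $140$.
\end{proof}

Put $r=10^{-4}$, and let $D_r=\{(s,t)\in\CC^2:|s|<r,\ |t|<r\}$.

\begin{proposition}\label{chartProp}
For every $x\in\Omega$ there are indices $0\leq p<q$ and a holomorphic
embedding $\varphi:D_r\to\Omega$ with $\varphi(0)=x$, such that the functions
\begin{equation*}
\zeta_j=\frac{1}{z_j\circ\varphi}\quad(j<p),\qquad
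\zeta_j=z_j\circ\varphi\quad(j\geq p)
\end{equation*}
are holomorphic on $D_r$ and have the following properties.
\begin{enumerate}
\item $\zeta_p(s,t)=\zeta_p(0)+s$ and $\zeta_q(s,t)=\zeta_q(0)+t$.
\item $|\zeta_j|\leq3$ for all $j$.
\item $\sum_{j\geq0}\sup_{D_r}|\zeta_j-\zeta_j(0)|\leq25$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $z_j=z_j(x)$. Let $p\geq 0$ be the least index such that $|z_j|<2$ for
all $j\geq p$. Let $q$ be the least index greater than $p$ such that
$|z_q|<3/4$. Thus $|z_j|\geq3/4$ for $p<j<q$.

Given $(s,t)\in D_r$, we look for a solution $z_j'=z_j+\delta_j$ of
\eqref{recurrence} with $\delta_p=s$ and $\delta_q=t$. For $p<j<q$ the
recurrence reads
\begin{equation}\label{fixedPoint}
\delta_j=\frac{1}{2z_j}
\left(\delta_{j+1}-\frac{\delta_{j-1}}{100}-\delta_j^2\right).
\end{equation}
If $q=p+1$, there is nothing to solve. In general, put
\begin{equation*}
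c_j=\max\left\{(3/4)^{j-p},\,(3/4)^{q-j}\right\},\qquad p\leq j\leq q,
\end{equation*}
so that $c_p=c_q=1$, and $c_{j\pm1}\leq\frac43c_j$ for $p<j<q$. If
$|\delta_j|\leq rc_j$ for all $j$, the right side of \eqref{fixedPoint} has
modulus at most
\begin{equation*}
\tfrac23\left(\tfrac43\cdot1.01+r\right)rc_j\leq rc_j .
\end{equation*}
So the right side of \eqref{fixedPoint} defines a map from the closed
polydisc $\{|\delta_j|\leq rc_j,\ p<j<q\}$ to itself. Its Lipschitz constant
in the supremum norm is at most $\frac23(1.01+2r)<1$. It therefore has a
unique fixed point. The fixed point is a uniform limit of iterates that are
polynomial in $(s,t)$, so it is holomorphic in $(s,t)$. It is zero when
$s=t=0$.

Extend $(z_j')_{p\leq j\leq q}$ to all $j\geq0$ by \eqref{recurrence}, and
set $\varphi(s,t)=(z_0',z_1')$. Then $\varphi$ is holomorphic,
$\varphi(0)=x$, and (1) holds. By (1), $\varphi$ is an embedding.

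We have $|z'_{q-1}|\leq2+r$ and $|z_q'|\leq\frac34+r$. By Lemma
\ref{orbitLemma}(1), $|z_j'|\leq(0.9)^{j-q}$ for $j\geq q$. In particular
$\varphi(D_r)\subset\Omega$.

If $p\geq1$, then $|z_{p-1}|\geq2$, and
\begin{equation*}
|z'_{p-1}-z_{p-1}|=100\left|\delta_{p+1}-2z_p\delta_p-\delta_p^2\right|
\leq600\,r<0.1 .
\end{equation*}
Hence $|z'_{p-1}|\geq1.9$ and $|z'_p|\leq2+r\leq1.2\,|z'_{p-1}|$. By Lemma
\ref{orbitLemma}(2), $\zeta_j$ is holomorphic and
$|\zeta_j|\leq70^{\,j-p+1}$ for $j<p$.

These bounds give (2), and they show that the sum in (3) is at most
\begin{equation*}
2\sum_{k\geq0}70^{-k}+2r\sum_{k\geq0}(3/4)^k+2\sum_{k\geq1}(0.9)^k<25 .
\qedhere
\end{equation*}
\end{proof}

Let $L$ be a complex manifold with holomorphic charts $\varphi_x:D\to L$,
$\varphi_x(0)=x$, one for each $x\in L$, all defined on the same polydisc
$D$. We call a differential form on $L$ \emph{uniform} if, for every $k$, its
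coefficients in these charts are bounded in $C^k(D)$ independently of $x$. A
\emph{uniform K\"ahler form} is a uniform, closed, real $(1,1)$-form that in
every one of these charts is at least a fixed positive multiple of the
Euclidean form. Such a metric is complete, because each ball of a fixed small
radius is relatively compact in a chart, and it has bounded geometry.

On $\Omega$ we use the charts of Proposition \ref{chartProp}, restricted to
$D_{r/2}$. We view each $z_j$ as a map from $\Omega$ to $\mathbb P^1$.

\begin{lemma}\label{sumLemma}
Let $\beta$ be a smooth form of degree $1$ or $2$ on $\mathbb P^1$. Then the
series $\widehat\beta=\sum_{j\geq0}z_j^*\beta$ converges in
$C^\infty_{\mathrm{loc}}(\Omega)$, and $\widehat\beta$ is uniform.
\end{lemma}

\begin{proof}
In one of the charts, the $j$th term is the pullback by $\zeta_j$ of the
expression of $\beta$ in the coordinate $z$ or $1/z$. Both expressions have
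bounded derivatives on the disc of radius $3$. By the Cauchy estimates, each
derivative of $\zeta_j$ of positive order is bounded on $D_{r/2}$ by a
constant times $\varepsilon_j=\sup_{D_r}|\zeta_j-\zeta_j(0)|$. Since $\beta$
has positive degree, every coefficient of the pullback has such a derivative,
or its conjugate, as a factor. So the $C^k$ norm of the $j$th term is at most
a constant times $\varepsilon_j$, where the constant depends only on $k$ and
$\beta$. Finally, $\sum_j\varepsilon_j\leq25$.
\end{proof}

\begin{theorem}\label{metricTheorem}
For every $n\geq2$, there are charts on $\CC^n$ as above, a uniform K\"ahler
form $\omega$, and a uniform $(2n-1)$-form $\Theta$, such that
\begin{equation*}
\omega^n=d\Theta .
\end{equation*}
In particular, $\omega$ is a complete K\"ahler metric of bounded geometry on
$\CC^n$. There is a constant $c>0$ such that
$\operatorname{area}(\partial U)\geq c\vol(U)$ for every relatively compact
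domain $U$ with smooth boundary, and the bottom of the spectrum of $-\Delta$
is positive.
\end{theorem}

\begin{proof}
Suppose first that $n=2$, and identify $\CC^2$ with $\Omega$. Let
\begin{equation*}
\sigma=\frac{i\,dz\wedge d\bar z}{(1+|z|^2)^2}
\end{equation*}
be the Fubini--Study form of $\mathbb P^1$, and put $\omega=\widehat\sigma$.
By Lemma \ref{sumLemma}, $\omega$ is closed and uniform. Every term of the
series is semipositive, and the terms $j=p$ and $j=q$ give
\begin{equation*}
\varphi^*\omega\geq\tfrac1{100}
\left(i\,ds\wedge d\bar s+i\,dt\wedge d\bar t\right).
\end{equation*}
So $\omega$ is a uniform K\"ahler form.

Choose a smooth real two-form $\sigma'$ on $\mathbb P^1$ that is supported in
the annulus $3\leq|z|\leq4$ and has the same integral as $\sigma$. Then
$\sigma-\sigma'=d\tau$ for a smooth real one-form $\tau$. The forms
$\alpha=\widehat{\sigma'}$ and $\eta=\widehat\tau$ are uniform, and
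\begin{equation*}
d\alpha=0,\qquad\omega-\alpha=d\eta .
\end{equation*}
By Lemma \ref{orbitLemma}(3), at each point of $\Omega$ at most one term of
the series for $\alpha$ is nonzero. That term is pulled back from a curve, so
$\alpha\wedge\alpha=0$. Therefore
\begin{equation*}
\omega^2=(\omega-\alpha)\wedge(\omega+\alpha)=d\Theta,\qquad
\Theta=\eta\wedge(\omega+\alpha).
\end{equation*}

For $n>2$, take $\Omega\times\CC^{n-2}$ with product charts and the form
$\omega+\omega_0$, where $\omega_0$ is the Euclidean form of $\CC^{n-2}$. Its
top power is the differential of the uniform form
$\binom n2\,\Theta\wedge\omega_0^{n-2}$.

Since $\Theta$ is bounded, Stokes' theorem gives the isoperimetric
inequality. By Cheeger's inequality, the spectrum of $-\Delta$ lies in
$[c^2/4,\infty)$.
\end{proof}

\begin{remark}
A sum of pullbacks along an orbit is the metric induced on the graph of the
iterates, which Gromov used to estimate entropy in \cite{Gr}. Here the sum is
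infinite. Its convergence comes from the attracting fixed point, and its
completeness from the expansion near the boundary of $\Omega$.
\end{remark}

\section{Case of a single leaf}\label{singleLeafSection}

Every connected Riemannian manifold of bounded geometry is a leaf of a
compact lamination, by a theorem of \'Alvarez L\'opez and Barral Lij\'o
\cite{AB}. We need the complex structure and the form $\Theta$ to extend as
well, so we give a direct construction.

\begin{proposition}\label{hullProp}
Let $L$ be a connected complex manifold with a uniform K\"ahler form
$\omega$ and a uniform form $\Theta$. Then $(L,\omega)$ is isomorphic to a
dense leaf of a compact K\"ahler lamination, and $\Theta$ extends to a
leafwise form that is continuous together with all its leafwise derivatives.
\end{proposition}

\begin{proof}
Choose $\varepsilon>0$ such that
$B(x,\varepsilon)\subset\varphi_x(\frac12D)$ for all $x$. Let
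$(x_i)_{i\in I}$ be a maximal $\varepsilon$-separated set, and put
$\varphi_i=\varphi_{x_i}$. The sets $\varphi_i(\frac12D)$ cover $L$. By
bounded geometry, each $\varphi_i(D)$ meets a bounded number of the others.
So $I$ is a finite disjoint union of sets $I_k$ such that the
$\varphi_i(D)$, $i\in I_k$, are pairwise disjoint.

Put $D'=\frac34D$, and fix a smooth function $\chi\geq0$ on $D$ with
$\{\chi>0\}=D'$. Let $(g_i)_{i\in I_k}$ be a family of functions on $D$ that
is uniformly bounded and uniformly Lipschitz. We write $[g_i]_k$ for the
function on $L$ that equals $(\chi g_i)\circ\varphi_i^{-1}$ on $\varphi_i(D)$
for $i\in I_k$, and zero elsewhere. It is bounded and Lipschitz. Let
$\mathcal S$ be the smallest set of functions on $L$ with the following two
properties.
\begin{enumerate}
\item For each $k$, it contains $[g_i]_k$ for each of these families: the
constant $1$; a fixed coordinate function of $D$; a fixed derivative, of any
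order $\geq0$, of a fixed coefficient of $\varphi_i^*\omega$ or of
$\varphi_i^*\Theta$; and the family that is $1$ for one index and $0$ for the
others.
\item If $F\in\mathcal S$ and $w\in D'$ has rational coordinates, then
$[F(\varphi_i(w))]_k\in\mathcal S$ for each $k$.
\end{enumerate}
The set $\mathcal S$ is countable. By (1), the map
$\iota=(F)_{F\in\mathcal S}:L\to\CC^{\mathcal S}$ is injective. Let $M$ be
the closure of its image. This space is compact and metrizable, and every
$F\in\mathcal S$ extends to it as a coordinate. The open sets
$U_k=\{[1]_k>0\}$ cover $M$, because $\max_k[1]_k$ has a positive lower bound
on $L$.

Let $T_k$ be the closure in $C(\overline{D'})^{\mathcal S}$ of the points
$t_i=(F\circ\varphi_i)_{F\in\mathcal S}$, $i\in I_k$. It is compact by the
Arzel\`a--Ascoli theorem. The evaluation map
\begin{equation*}
e_k:\overline{D'}\times T_k\to M,\qquad e_k(z,t)=(t_F(z))_{F\in\mathcal S},
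\end{equation*}
is continuous, and $e_k(z,t_i)=\iota(\varphi_i(z))$. Its image is compact and
contains $U_k\cap\iota(L)$, so it contains $U_k$. By continuity, at the point
$e_k(z,t)$ we have
\begin{equation*}
[1]_k=\chi(z),\qquad[z^a]_k=\chi(z)\,z^a,\qquad
[F(\varphi_i(w))]_k=\chi(z)\,t_F(w),
\end{equation*}
where $z^1,\dots,z^n$ are the coordinates of $z$. Hence
$e_k^{-1}(U_k)=D'\times T_k$, and $e_k$ is injective on this set. Since $e_k$
is a closed map, it restricts to a homeomorphism from $D'\times T_k$ to
$U_k$. These are the flow boxes.

To examine the changes of coordinates, suppose that $e_k(z,t)=e_l(z',t')$
with $z,z'\in D'$. Choose $i_\nu\in I_k$ with $t_{i_\nu}\to t$. For large
$\nu$ we have $\varphi_{i_\nu}(z)=\varphi_{j_\nu}(z'_\nu)$ with
$j_\nu\in I_l$, and $(z'_\nu,t_{j_\nu})\to(z',t')$. By the uniform bounds on
the metric, the holomorphic maps $\varphi_{j_\nu}^{-1}\circ\varphi_{i_\nu}$
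send a fixed neighborhood of $z$ into $D'$. A subsequence converges to a
holomorphic map $g$, and $e_k(w,t)=e_l(g(w),t')$ for $w$ near $z$. So the
continuous map $e_l^{-1}\circ e_k$ is holomorphic along plaques, and its
transverse component is locally constant along them. Thus $M$ is a lamination
by complex manifolds.

By (1), the coefficients of $\omega$ and $\Theta$, and all their leafwise
derivatives, extend continuously to each flow box. The compatibility between
flow boxes, the equation $d\omega=0$, and the uniform lower bound on $\omega$
pass to the limit. Finally, a plaque of $U_k$ that meets $\iota(L)$ is one of
the sets $\iota(\varphi_i(D'))$, by the injectivity of $e_k$. So $\iota(L)$
is a leaf, and it is dense by construction.
\end{proof}

\begin{theorem}\label{counterexampleTheorem}
For every $n\geq2$, there is a compact K\"ahler lamination of dimension $n$
that has a dense leaf biholomorphic to $\CC^n$ and has no invariant
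transverse measure.
\end{theorem}

\begin{proof}
Apply Proposition \ref{hullProp} to the forms of Theorem \ref{metricTheorem}.
By continuity, $\omega^n=d\Theta$ on every leaf of the resulting lamination.
An invariant transverse measure would define a current of integration along
the leaves. This current is positive on $\omega^n$. It vanishes on $d\Theta$,
by a partition of unity and Stokes' theorem on the plaques. This is a
contradiction.
\end{proof}

\begin{remark}
The lamination in Theorem \ref{counterexampleTheorem} is abstract, and its
dense leaf is open, so it is not minimal. We do not know whether there is a
minimal example, or one that is holomorphically embedded in a projective
manifold.
\end{remark}

\section{Examples}\label{examplesSection}

\begin{example}\label{BorelExample}
The K\"ahler condition cannot be dropped from Theorem \ref{mainTheorem}. Let
$\Gamma$ be a cocompact lattice in $\mathrm{SL}_2(\CC)$, and let $B$ be the
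upper triangular subgroup. The orbits of $B$ form a holomorphic foliation of
$\Gamma\backslash\mathrm{SL}_2(\CC)$, and every leaf is covered by $\CC^2$.
Left-invariant forms on $B$ define leafwise forms. Let $\nu$ be a
left-invariant volume form. For a left-invariant vector field $X$ we have
\begin{equation*}
d(X\lrcorner\,\nu)=-(\operatorname{tr}\operatorname{ad}X)\,\nu .
\end{equation*}
Since $B$ is not unimodular, $\nu$ is leafwise exact, and so there is no
invariant transverse measure.
\end{example}

\begin{example}
It is not enough that the leaves be swept out by entire curves. Let $M_1$ be
the unit tangent bundle of a closed hyperbolic surface, with its weak stable
foliation. The leaves are the orbits of the real affine group, so the
leafwise area form is exact, as in Example \ref{BorelExample}. Let $E$ be an
elliptic curve, and foliate $M_1\times E$ by the products of these leaves
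with $E$. This is a K\"ahler lamination whose leafwise volume form is exact,
so it has no invariant transverse measure. Its leaves are covered by the
product of a half-plane and $\CC$. All but countably many of them are the
product of a half-plane and $E$, and the half-plane supplies the functions
predicted by Corollary \ref{pshCor}.
\end{example}

\begin{example}
In the lamination of Theorem \ref{counterexampleTheorem}, the dense leaf
$L\cong\CC^n$ is ultra-Liouville. By Corollary \ref{pshCor}, the
ultra-Liouville leaves nevertheless form a null set for every harmonic
measure. One can also see directly where the proof of Theorem
\ref{mainTheorem} stops on $L$. Take $R=1$, and suppose that $L\subset G_A$
for some $A$. Applying \eqref{fineIneq} along geodesics to $u_{x,\lambda}$,
with $\lambda=Ae^{\delta N}$, we get
\begin{equation*}
\vol B(x,N)\leq C A^ne^{n\delta N}.
\end{equation*}
For $n\delta<c$ this contradicts the isoperimetric inequality of Theorem
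\ref{metricTheorem}. Thus, for small $\delta$, the Harnack inequality
\eqref{fineIneq} holds at each point of $L$, but the constant $A$ that it
requires is unbounded on $L$.
\end{example}

\end{document}
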